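\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bbQ}{{\mathbb{Q}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\calC}{{\mathcal{C}}}
\newcommand{\calX}{{\mathcal{X}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{deff}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Markoff spectra]{Growth of the Markoff spectra of indefinite quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of the Markoff spectrum of indefinite quaternary
quadratic forms: the number of classes with normalized minimum at least $1/X$ is
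$\alpha X\log X+\beta X+O(X^{1/2+\eps})$. For ternary forms, where the leading
term is due to Gamburd, Ghosh, Sarnak and Whang, we find the next two terms, of
orders $X$ and $X/\sqrt{\log X}$. In both cases the number of distinct points of
the spectrum grows linearly. We also count forms in any number $n\geq 3$ of
variables by their least positive value.
\end{abstract}
\maketitle

\section{Introduction}

Markoff asked how far from zero the values of an indefinite quadratic form can
stay. Let $F$ be a real, non-degenerate, indefinite quadratic form in $n$
variables, and let $D(F)$ be the determinant of its matrix of second derivatives.
Put
\[
\kappa(F)=\inf_{v\in\bbZ^n\setminus\{0\}}|F(v)|
\quad\text{ and }\quad
\mu(F)=\frac{\kappa(F)^n}{|D(F)|}.
\]
The numbers $\mu(F)$ form the Markoff spectrum in dimension $n$. We consider forms
up to the action of $\GL_n(\bbZ)$ and multiplication by positive scalars, neither
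of which changes $\mu$. Let $M_n(X)$ be the number of such classes with
$\mu(F)\geq 1/X$, and let $N_n(X)$ be the number of distinct values of $\mu$ on them.

Assume that $n\geq 3$. Margulis \cite{Ma1} proved that $\mu(F)=0$ unless $F$ is
proportional to an integral form. By Meyer's theorem an indefinite integral form in
five or more variables represents zero. Thus there are exactly two non-trivial
spectra beyond the binary one, those for $n=3$ and $n=4$. Their first points were
found by Markoff \cite{Mk} and Oppenheim \cite{Op}, respectively. In his 1990 ICM
address Margulis \cite[p.~208]{Ma2} raised the problem of estimating the number of
points above a given level. For ternary forms, Mohammadi \cite{Mo} obtained a
polynomial bound, and Gamburd, Ghosh, Sarnak and Whang \cite{GGSW} recently proved
that $M_3(X)$ is asymptotic to a constant times $X\log X$. (In their notation
$M_3(X)=2\,\mathrm{MAR}(X/8)$.) Their proof is by dominated convergence and gives
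no error term. To our knowledge, no asymptotic formula was known for $M_4$, or for
$N_3$ and $N_4$.

There is also a one-sided spectrum, which is non-trivial in every dimension. Let
$\kappa^+(F)$ be the infimum of the positive values of $F$ on $\bbZ^n$, and define
$M_n^+(X)$ with $\kappa^+$ in place of $\kappa$. For the first points of this
spectrum see \cite{Ja} and the references there. We prove the following.

\begin{main}
There are constants $\alpha_n,\alpha_n^+,\gamma,\delta_n>0$ and
$\beta_n,\beta_n^+\in\bbR$ such that the following hold, for every $\eps>0$, as
$X\to\infty$.
\begin{enumerate}
\item $M_4(X)=\alpha_4X\log X+\beta_4X+O(X^{1/2+\eps})$.
\item $\displaystyle M_3(X)=\alpha_3X\log X+\beta_3X-\frac{\gamma X}{\sqrt{\log X}}
+O\Big(\frac{X}{(\log X)^{3/2}}\Big)$.
\item $N_n(X)\sim\delta_nX$ for $n=3$ and $n=4$.
\item $M_n^+(X)=\alpha_n^+X\log X+\beta_n^+X+O(X^{\sigma_n+\eps})$ for every
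$n\geq 3$, where $\sigma_3=8/9$, and $\sigma_n=1/2$ for $n\geq4$.
\end{enumerate}
\end{main}

The leading constants in (1), (2) and (4) are given by the series (\ref{alpha}).
The third term in (2) comes from isotropic genera that contain more than one class.
It shows that the ternary analogue of (1) is false, with any power saving.

We use two ideas from \cite{GGSW}. The first is to sort forms by their ``root
packet'', that is, by their local classes at $2$ and at the primes whose square
divides $D(F)$. The second is to bound the minimum by Watson's method \cite{Wa}
combined with the estimate of Burgess. For $n=3$ the root packet does not determine
the minimum, because a prime that divides $D(F)$ only once can obstruct a small
value. We deal with this by inspecting further primes only when they divide the
current candidate for the minimum. The information collected in this way is the
{\em core} of the form. Cores are the leaves of a decision tree, and this gives an
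efficient bound for sums over them. Once the core is fixed, we write the class
number of a genus as a sum over spinor characters. The generating series of the
classes then becomes a combination of products of two quadratic $L$-functions.

Section 2 contains the facts on genera and spinor genera that we need, and Section
3 the bound for the minimum. Cores are defined in Section 4. In Section 5 we count
the forms with a given core, and in Section 6 we sum over cores, which proves (4).
Sections 7, 8 and 9 deduce (1), (2) and (3).

\section{Arithmetic}\label{arithmetic}

Throughout, $n\geq3$. The letter $\eps$ denotes an arbitrarily small positive
number, not always the same. Implied constants may depend on $n$, on $\eps$ and on
other fixed exponents, but never on the form. We write $\omega(k)$ for the number
of primes dividing $k$.

If $F$ is not proportional to an integral form, then its values on $\bbZ^n$ are
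dense in $\bbR$ (see \cite{Ma1,DM}), so $\kappa(F)=\kappa^+(F)=0$. Otherwise exactly
one positive multiple of $F$ has relatively prime integer coefficients. From now
on a {\em form} is a non-degenerate indefinite form with relatively prime integer
coefficients, and a {\em class} is a $\GL_n(\bbZ)$-class. For every prime $p$, a
form takes some value prime to $p$. Let $F_p$ denote the class of $F$ over
$\bbZ_p$. The {\em genus} of $F$ consists of all forms with the same signature and
the same $F_p$ for every $p$.

Let $D=D(F)$. We call a prime $p$ {\em wild} if $p=2$ or $p^2\mid D$, {\em tame}
if it is odd and divides $D$ exactly once, and {\em good} if $p\nmid 2D$. For odd
$p$, the rank of $F$ modulo $p$ is at least $n-v_p(D)$. Let $P$ be the product of
the odd primes at which this rank is one. Then $P^{n-1}\mid D$.

The next proposition is standard, see \cite[Chapters 6, 8 and 9]{Ca}. Its first
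three parts follow from the Jordan decomposition and Hensel's lemma.

\begin{prop}\label{local}
\begin{enumerate}
\item At a good prime, $F_p$ is determined by $D$ modulo $\bbZ_p^{\times2}$, and its
Hasse invariant is $1$. At a tame prime there are four possible classes. They are
distinguished by $D$ modulo $\bbZ_p^{\times 2}$ and by the Hasse invariant.
\item The number of possible $F_p$ with $v_p(D)=k$ is $O((k+1)^n)$, uniformly in $p$.
\item Let $p$ be odd. If $F$ has rank at least $2$ modulo $p$, then $F_p$ represents
all units. If the rank is at least $3$, then $F_p$ is isotropic and represents all
of $\bbZ_p$.
\item Suppose we are given an integer $D\neq0$, an indefinite signature compatible
with the sign of $D$, and for every $p$ a primitive class over $\bbZ_p$ of
determinant $D$. These come from a form if and only if the product of their Hasse
invariants, including the real one, is $1$.
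\end{enumerate}
\end{prop}

Let $S$ be a finite set of primes that contains all wild primes. We associate to it
\begin{equation}\label{notation}
m=\prod_{p\in S}p^{v_p(D)},\qquad b=\frac{|D|}{m},\qquad
q=8\prod_{p\mid m,\ p\neq2}p .
\end{equation}
Thus $b$ is the product of the tame primes outside $S$. Let $\calX$ be the group of
real Dirichlet characters modulo $q$. We identify each of them with the primitive
character that induces it. Note that $|\calX|\ll m^\eps$.

We now recall the theory of spinor genera \cite[\S\S101--104]{OM}. View $F$ as a
lattice $L$ in a rational quadratic space $V$. Let $\theta$ be the spinor norm and
let $J$ be the idele group of $\bbQ$. Put
$\theta_p=\theta(\SO(L_p))\subseteq\bbQ_p^\times$ and
$\Theta=\bbR^\times\times\prod_p\theta_p$, where the product is taken inside $J$.
The lattices in the genus of $L$ are the lattices $gL$ with $g$ an adelic point of
$\SO(V)$. Since $F$ is indefinite, Eichler's theorem says that $gL\mapsto\theta(g)$
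is a bijection from the proper classes in the genus onto $J/\bbQ^\times\Theta$.
At a good prime $\theta_p=\bbZ_p^\times\bbQ_p^{\times2}$. At a tame prime
$\theta_p=\bbQ_p^\times$. Indeed, in that case $L_p$ is the orthogonal sum of a
unimodular lattice of rank at least $2$, which supplies all units, and of a line
whose reflection has spinor norm of odd valuation.

\begin{prop}\label{classnumber}
There is a subgroup $\Xi\subseteq\calX$, depending only on the classes $F_p$ for
$p\mid 2m$, such that the number of classes in the genus of $F$ is
\[
\sum_{\xi\in\Xi}\ \prod_{p\mid b}\frac{1+\xi(p)}{2}.
\]
\end{prop}
\begin{proof}
For each $p$ choose a vector in $L_p$ on which $F$ takes a unit value $j_p$. The
reflection $\rho_p$ in this vector preserves $L_p$ and has spinor norm $j_p$. Let
$j$ be the idele with components $j_p$ and real component $1$. If $\rho$ is a
reflection of $V$, then $\rho g_pL_p=\rho g_p\rho_pL_p$ for all $p$. Hence $\rho$
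acts on $J/\bbQ^\times\Theta$ as multiplication by $j$. The number of classes in the
genus is therefore the number of characters $\xi=(\xi_p)$ of $J/\bbQ^\times$ that are
trivial on $\Theta$ and on $j$.

Such a character is quadratic, and it is unramified at all $p\nmid 2m$, so it
belongs to $\calX$. Let $\Xi$ consist of those $\xi\in\calX$ that are trivial on
$\bbR^\times$ and on $\theta_p$ for $p\mid2m$, and satisfy
$\prod_{p\mid 2m}\xi_p(j_p)=1$. Good primes impose no further condition. A prime
$p\mid b$ imposes the condition $\xi(p)=1$.
\end{proof}

The following result is classical, see \cite[Chapter 9, Theorem 1.5]{Ca} for
$n\geq4$, and \cite{JW,Kn} for $n=3$. We include the short argument for the ternary
statement in the form in which we use it.

\begin{prop}\label{represent}
Let $t\neq0$ be an integer represented by $F_p$ for every $p$. If $n\geq4$, then $F$
represents $t$. The same is true for $n=3$ provided that $v_p(tD)$ is odd for some
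prime $p$ that is not wild.
\end{prop}
\begin{proof}
Let $n=3$. By the theorems of Hasse--Minkowski and Witt, some lattice $gL$ in the
genus contains a vector $v$ with $F(v)=t$. The spinor norms of the adelic points of
$\SO(v^\perp)$ are the norms of the ideles of $E=\bbQ(\sqrt{-2tD})$. Together with
$\bbQ^\times$ they generate a subgroup of index $2$ in $J$. This subgroup does not
contain $\bbZ_p^\times$, since $E$ is ramified at $p$. But
$\bbZ_p^\times\subseteq\theta_p$. Hence there is an adelic point $h$ of
$\SO(v^\perp)$ such that $\theta(hg)\in\bbQ^\times\Theta$. The lattice $hgL$ contains
$v$ and is isometric to $L$.
\end{proof}

\section{Small values}

The argument in this section is that of Watson \cite{Wa}, as refined in
\cite[Section 2.1]{GGSW}. We need it for a divisor $m$ of the determinant, so we
repeat it. Burgess's estimate \cite{Bu} says that if $e>1$ is odd and squarefree
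and $k\geq2$ is a fixed integer, then the sum of the Jacobi symbol
$(\frac{\cdot}{e})$ over any $N$ consecutive integers is
$O(N^{1-1/k}e^{(k+1)/4k^2+\eps})$.

\begin{lemma}\label{small}
Let $S$ and $m$ be as in (\ref{notation}). There is a positive integer
$t\ll P^{1/4}m^\eps$, prime to $2m$ and not a square, that is represented by $F_p$
for every $p\in S$.
\end{lemma}
\begin{proof}
Let $a$ be an odd value of $F$. For $p\mid P$ let $\eta_p$ be the Legendre symbol of
a value of $F$ prime to $p$. By Proposition \ref{local}(3), an integer $t$ is
represented at all $p\in S$ as soon as
\[
(t,m)=1,\qquad t\equiv a \pmod 8,\qquad
\Big(\frac tp\Big)=\eta_p\ \text{ for } p\mid P .
\]
Let $Z$ be the number of such $t$ in $[1,T]$. Put $\eta_e=\prod_{p\mid e}\eta_p$. By
inclusion and exclusion,
\[
2^{\omega(P)}Z=\sum_{e\mid P}\eta_e\sum_{d\mid q/8}(-1)^{\omega(d)}
\sum_{\substack{1\leq x\leq T/d\\ dx\equiv a\ (8)}}\Big(\frac{dx}{e}\Big).
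\]
For $e=1$ the inner sum is $T/8d+O(1)$. For $e>1$ it is, up to sign, a sum of the
Jacobi symbol over at most $T$ consecutive integers, because $8$ is invertible
modulo $e$. Hence
\[
2^{\omega(P)}Z=\frac T8\prod_{p\mid q/8}\Big(1-\frac1p\Big)
+O\big(T^{1-1/k}P^{(k+1)/4k^2}m^\eps\big).
\]
The main term is $\gg Tm^{-\eps}$. There are at most $\sqrt T$ squares, and removing
them from the count only affects the error term. So a suitable $t$ exists as soon as
$T$ is a large multiple of $P^{(k+1)/4k}m^{2k\eps}$. Since $P\leq m$, it remains to
take $k$ large and then $\eps$ small.
\end{proof}

\begin{cor}\label{watson}
Every form satisfies $\kappa^+(F)\ll P^{1/4}|D|^\eps$.
\end{cor}
\begin{proof}
Apply the lemma to the set of all primes dividing $2D$. The integer $t$ is
represented by every $F_p$, and some good prime divides it to an odd power. By
Proposition \ref{represent} it is a value of $F$.
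\end{proof}

\section{Cores}\label{cores}

We treat the two minima together. Fix one of the two ordered lists
\[
1,-1,2,-2,3,-3,\ldots\qquad\text{ or }\qquad 1,2,3,\ldots
\]
and call its members {\em candidates}. Let $\tau(F)$ be the first candidate
represented by $F$. For the second list $\tau(F)=\kappa^+(F)$. For the first list
$|\tau(F)|\leq\kappa^+(F)$, and $|\tau(F)|=\kappa(F)$ if $F$ is anisotropic.

If $S$ is a finite set of primes containing the wild primes, let $t(S)$ be the first
candidate that is represented by $F_p$ for all $p\in S$. Let $S_0$ be the set of wild
primes. If $n\geq4$, put $S=S_0$. If $n=3$, define
\[
S_{i+1}=S_i\cup\{\text{primes dividing } t(S_i)\}.
\]
These sets stabilize, since $|t(S_i)|\leq|\tau(F)|$. Let $S$ be their union. In
either case define $m$, $b$ and $q$ by (\ref{notation}), and put $t=t(S)$.

\begin{deff}
The core of $F$ consists of its signature, the set $S$, the integer $m$, and the
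classes $F_p$ for $p\mid 2m$. Write $m=rs$, where $r$ is composed of wild primes and
$s$ of tame primes. The root of the core consists of the signature, the integer $r$,
and the classes $F_p$ for $p\mid 2r$.
\end{deff}

About a good prime in $S$, the core records only that it is good. This is all that
the construction uses, since at such a prime every candidate is represented. In
particular a core $c$ determines $t$, $P$, $q$, $\calX$ and $\Xi$. We put
\[
u_c=\frac{|t|^n}{m}\qquad\text{ and }\qquad U_c=\frac{P^{n/4}}{m}.
\]
By Lemma \ref{small},
\begin{equation}\label{tbound}
|t|\ll P^{1/4}m^\eps,\qquad u_c\ll U_cm^\eps,\qquad |\log u_c|\ll\log 2m .
\end{equation}

\begin{prop}\label{core}
Let $c$ be the core of $F$.
\begin{enumerate}
\item A form $F'$ has core $c$ if and only if it has the signature of $F$,
$F'_p=F_p$ for $p\mid2m$, and $|D(F')|/m$ is a squarefree integer with no prime
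factor in $S$.
\item If $b>1$, then $\tau(F)=t$.
\end{enumerate}
\end{prop}
\begin{proof}
The conditions in (1) are clearly necessary. If they hold, then $F$ and $F'$ have the
same wild primes, and they represent the same candidates at each $p\in S$. So the
construction takes the same steps for both.

No candidate before $t$ is represented by $F$. Let $p\notin S$. If $n\geq4$, the
rank of $F$ modulo $p$ is at least $3$. If $n=3$, the rank is at least $2$ and
$p\nmid t$. In both cases $F_p$ represents $t$. If $n=3$ and $p\mid b$, then
$v_p(tD)=1$. Now (2) follows from Proposition \ref{represent}.
\end{proof}

The next two lemmas say that the primes added for $n=3$ cost almost nothing.

\begin{lemma}\label{fewprimes}
If $\lambda>1/2$, then $\prod_{p\in S}(1+4p^{-\lambda})\ll m^\eps$.
\end{lemma}
\begin{proof}
We first show that $|S|\ll(\log 2m)^2$. This is clear for $n\geq4$. Let $n=3$. If
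$t(S_{i+1})\neq t(S_i)$, then $t(S_i)$ is not represented at some prime in
$S_{i+1}\setminus S_i$. That prime is tame, so it divides $s$. Hence the sequence
$t(S_i)$ takes at most $\omega(s)+1$ values. Each of them is at most $|t|\ll m$ in
absolute value, so it has $O(\log 2m)$ prime factors. This gives the bound on $|S|$.

We may assume that $\lambda<1$. Then
\[
\sum_{p\in S}p^{-\lambda}\ll|S|^{1-\lambda}\ll(\log 2m)^{2-2\lambda},
\]
and the lemma follows since $2-2\lambda<1$.
\end{proof}

\begin{lemma}\label{tree}
Let $\lambda>1/2$. The sum of $s^{-\lambda}$ over all cores with a given root is
$O(r^\eps)$.
\end{lemma}
\begin{proof}
For $n\geq4$ there is only one such core, and $s=1$. For $n=3$ we argue as in the
proof of Kraft's inequality for prefix codes. Fix $\nu$ with $1/2<\nu<\lambda$.
Independently for each prime $p\nmid2r$, choose one of five labels at random: the
label ``good'' with probability $1/(1+4p^{-\nu})$, or one of the four tame classes,
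each with probability $p^{-\nu}/(1+4p^{-\nu})$. For a core $c$ with the given root,
let $E_c$ be the event that the labels of the primes in $S\setminus S_0$ are those
recorded in $c$.

These events are disjoint. Indeed, suppose that one labelling lies in both $E_c$ and
$E_{c'}$. The set $S_{i+1}$ is determined by the root, by $S_i$, and by the labels
on $S_i\setminus S_0$. By induction $c$ and $c'$ have the same sets $S_i$, with the
same labels, so $c=c'$. By Lemma \ref{fewprimes}, the probability of $E_c$ is
\[
s^{-\nu}\prod_{p\in S\setminus S_0}(1+4p^{-\nu})^{-1}\gg s^{-\nu}(rs)^{-\eps}
\geq s^{-\lambda}r^{-\eps}
\]
when $\eps\leq\lambda-\nu$. The sum of these probabilities is at most $1$.
\end{proof}

Recall that $\sigma_3=8/9$, and $\sigma_n=1/2$ for $n\geq4$.

\begin{prop}\label{converge}
Let $\sigma_n<\sigma<1$, and let $\eps$ be small enough in terms of $\sigma$ and $n$.
\begin{enumerate}
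\item If $n=3$, then $\sum_cU_c^\sigma q^{1-\sigma}m^\eps<\infty$.
\item If $n\geq4$, there is $\delta>0$ such that, for every odd squarefree $e$,
\[
\sum_{c\,:\,e\mid m}U_c^\sigma m^\eps\ll e^{-1-\delta}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
By Proposition \ref{local}(2), there are $O(r^\eps)$ roots with a given $r$. Every
odd prime that divides $r$ does so at least twice, and every prime that divides $P$
divides $r$ at least $n-1$ times.

Let $n=3$. We have $q\leq 8s\prod_{p\mid r}p$. Thus $s$ enters the sum with the
exponent $1-2\sigma+\eps<-1/2$, and by Lemma \ref{tree} the sum over the cores with a
given root contributes a factor $O(r^\eps)$. The remaining sum over the pairs $(r,P)$
is bounded by an Euler product. Its factor at $2$ is finite. Its factor at an odd
prime is $1+O(p^{y})$, where
\[
y=\tfrac34\sigma-2\sigma+(1-\sigma)+O(\eps)=1-\tfrac94\sigma+O(\eps)<-1 .
\]

Let $n\geq4$, so that $m=r$. Now the factor at an odd prime is
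\[
1+O\big(p^{-2\sigma+O(\eps)}+p^{(n/4-(n-1))\sigma+O(\eps)}\big).
\]
Since $n-1-n/4\geq2$, this is $1+O(p^{-1-2\delta})$ for some $\delta>0$. If $p\mid e$,
the term $1$ is absent. The product is therefore $O(e^{-1-\delta})$.
\end{proof}

In view of (\ref{tbound}), it follows for every $n$ that the numbers $u_c$ are
bounded, and that
\begin{equation}\label{summable}
\sum_cu_c^\sigma m^\eps<\infty\qquad\text{ if }\sigma>\sigma_n
\text{ and $\eps$ is small.}
\end{equation}

\section{Forms with a given core}\label{given}

Fix a core $c$, and let $b_0$ be the value of $b$ for one form with this core. We
say that a positive integer $b$ is {\em admissible} if it is squarefree, has no prime
factor in $S$, and satisfies $\chi(b)=\chi(b_0)$ for all $\chi\in\calX$. The last
condition means that $b/b_0$ is a square in $\bbZ_p^\times$ for all $p\mid2m$. Hence
every form with core $c$ has an admissible $b$.

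\begin{prop}\label{genera}
Let $b>1$ be admissible. The forms with core $c$ and $|D|=mb$ make up
$2^{\omega(b)-1}$ genera. The number of their classes is
\[
\frac12\sum_{\xi\in\Xi}\ \prod_{p\mid b}(1+\xi(p)).
\]
\end{prop}
\begin{proof}
By Propositions \ref{core}(1) and \ref{local}(1), such a genus is specified by its
Hasse invariants at the primes dividing $b$. By Proposition \ref{local}(4) these can
be chosen freely, subject to one condition on their product. The second statement now
follows from Proposition \ref{classnumber}.
\end{proof}

For a real primitive character $\chi$ and a fixed $\eta>0$, put
\[
I(\chi)=\int_{-\infty}^{\infty}\frac{|L(\frac12+ix,\chi)|^2}{(1+|x|)^{1+\eta}}\,dx .
\]
Let $f(\chi)$ be the conductor of $\chi$. Jutila \cite{Ju} proved that, for
$Q,T\geq2$,
\[
\sum_{f(\chi)\leq Q}\ \int_{-T}^{T}|L(\tfrac12+ix,\chi)|^2\,dx\ll(QT)^{1+\eps},
\]
where the sum is over real primitive characters. Summing over dyadic ranges of $Q$
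and $T$ gives, for all $\eta,\delta>0$,
\begin{equation}\label{jutila}
\sum_\chi I(\chi)f(\chi)^{-1-\delta}<\infty .
\end{equation}
Now fix $\sigma$ with $1/2<\sigma<1$, take $\eta$ small in terms of $\sigma$ and
$\eps$, and put
\[
K_c=\min\Big(q^{1-\sigma},\ 1+\sum_{\chi\in\calX}I(\chi)\Big).
\]

\begin{lemma}\label{divisor}
For $\chi_1,\chi_2\in\calX$ and all $y>0$,
\[
\sum_{k_1k_2\leq y}\chi_1(k_1)\chi_2(k_2)
=\Res_{w=1}L(w,\chi_1)L(w,\chi_2)\frac{y^w}{w}+O(y^\sigma q^\eps K_c).
\]
\end{lemma}
\begin{proof}
Let $\Delta$ be the difference between the sum and the residue. Since
$L(1,\chi)\ll\log q$ for $\chi\neq1$, we have the trivial bound
$\Delta\ll y(1+|\log y|)\log q$. It proves the lemma for $y\leq1$. It also gives
$\Delta\ll y^\sigma q^{1-\sigma+\eps}$ for $y\leq q$. Dirichlet's hyperbola method
and the P\'olya--Vinogradov inequality give $\Delta\ll(yq)^{1/2}\log q$, and hence
the same bound for $y\geq q$.

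For the other bound let $y\geq1$. Apply Perron's formula, truncated at height
$T=(2yq)^4$, and move the contour to the line $\mathrm{Re}\,w=1/2$. The truncation
error is $O(y^\eps)$. On the horizontal segments the product of the $L$-functions is
$O((qT)^{1/2+\eps})$ by the convexity bound, so these segments contribute $O(1)$. The
vertical segment contributes $O\big(y^{1/2}T^\eta(I(\chi_1)+I(\chi_2))\big)$. This is
acceptable when $4\eta\leq\min(\eps,\sigma-1/2)$.
\end{proof}

Let $A_c(Y)$ be the number of classes with core $c$ and $1<b\leq Y$.

\begin{prop}\label{onecore}
For all $Y>0$,
\[
A_c(Y)=\alpha_cY\log Y+\beta_cY+O(Y^\sigma m^\eps K_c),
\]
where $\beta_c\ll m^\eps$ and
\[
\alpha_c=\frac{1}{2|\calX|}\prod_{p\in S}\Big(1-\frac1p\Big)^2
\prod_{p\notin S}\Big(1+\frac2p\Big)\Big(1-\frac1p\Big)^2\in(0,1).
\]
\end{prop}
\begin{proof}
For $\chi_1,\chi_2\in\calX$ let $T(Y;\chi_1,\chi_2)$ be the sum of
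$\prod_{p\mid b}(\chi_1(p)+\chi_2(p))$ over the squarefree $b$ with $1<b\leq Y$ and
with no prime factor in $S$. By Proposition \ref{genera} and orthogonality of
characters,
\begin{equation}\label{orthogonality}
A_c(Y)=\frac1{2|\calX|}\sum_{\chi\in\calX}\sum_{\xi\in\Xi}\chi(b_0)\,
T(Y;\chi,\chi\xi).
\end{equation}
Define $G(w)=\sum_dg(d)d^{-w}$ by
\[
\prod_{p\notin S}\big(1+(\chi_1(p)+\chi_2(p))p^{-w}\big)=L(w,\chi_1)L(w,\chi_2)G(w).
\]
The Euler factor of $G$ at $p\in S$ is $(1-\chi_1(p)p^{-w})(1-\chi_2(p)p^{-w})$. At
$p\notin S$ it is a polynomial in $p^{-w}$ of degree at most $3$, with bounded
coefficients and no linear term. So Lemma \ref{fewprimes} gives
\[
\sum_d|g(d)|d^{-\sigma}\ll m^\eps .
\]
In particular $G(1)$ and $G'(1)$ are $O(m^\eps)$. Apply Lemma \ref{divisor} with
$y=Y/d$, multiply by $g(d)$, and sum over all $d\geq1$. The term $b=1$ occurs only
when $Y\geq1$, so it can be absorbed in the error. We obtain
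\[
T(Y;\chi_1,\chi_2)=\Res_{w=1}L(w,\chi_1)L(w,\chi_2)G(w)\frac{Y^w}{w}
+O(Y^\sigma m^\eps K_c).
\]
Now substitute this in (\ref{orthogonality}) and use $|\Xi|\ll m^\eps$. The pole is
double only for $\chi=\xi=1$, and that term gives $\alpha_c$.
\end{proof}

\section{The Main Theorem}\label{s:main}

For a non-empty set $\calC$ of cores, let $M_\calC(X)$ be the number of classes of
forms $F$ with core in $\calC$ and with $|D(F)|\leq|\tau(F)|^nX$.

\begin{thm}\label{sum}
There is a constant $\beta_\calC$ such that
\[
M_\calC(X)=\alpha_\calC X\log X+\beta_\calC X+O(X^{\sigma_n+\eps}),
\]
where
\begin{equation}\label{alpha}
\alpha_\calC=\sum_{c\in\calC}\alpha_cu_c>0 .
\end{equation}
\end{thm}

Fix $\sigma$ with $\sigma_n<\sigma<1$. We prove the formula with the error
$O(X^\sigma)$, in four steps.

\smallskip
{\it Claim 1.} The classes with $b=1$ contribute $O(X^\sigma)$.

For each core there is at most one genus with $b=1$. By Proposition
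\ref{classnumber} it has $O(m^\eps)$ classes. For each of them $|D|=m$, so Corollary
\ref{watson} gives $|\tau(F)|^n/|D|\ll U_cm^\eps$. A class is counted only if
$(X|\tau(F)|^n/|D|)^\sigma\geq1$. The number of those counted is therefore
$O(X^\sigma\sum_cU_c^\sigma m^\eps)$, and the series converges by Proposition
\ref{converge}. \qed

\smallskip
{\it Claim 2.} The classes with $b>1$ contribute $\sum_{c\in\calC}A_c(u_cX)$.

For these classes $\tau(F)=t$, by Proposition \ref{core}(2). The inequality
$mb\leq|t|^nX$ is the same as $b\leq u_cX$. \qed

\smallskip
{\it Claim 3.} The main terms of Proposition \ref{onecore}, taken at $Y=u_cX$, add up
to $\alpha_\calC X\log X+\beta_\calC X$.

This holds with $\beta_\calC=\sum_{c\in\calC}u_c(\alpha_c\log u_c+\beta_c)$. The series
for $\alpha_\calC$ and $\beta_\calC$ converge absolutely, by (\ref{tbound}) and
(\ref{summable}). \qed

\smallskip
{\it Claim 4.} The error terms add up to $O(X^\sigma)$.

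We must show that $\sum_cU_c^\sigma m^\eps K_c$ converges. For $n=3$ we use
$K_c\leq q^{1-\sigma}$ and Proposition \ref{converge}(1). For $n\geq4$ we use the
other bound for $K_c$. If $\chi\in\calX$, then the odd part $e$ of $f(\chi)$ divides
$m$, and $e\geq f(\chi)/8$. Hence, by Proposition \ref{converge}(2),
\[
\sum_cU_c^\sigma m^\eps\Big(1+\sum_{\chi\in\calX}I(\chi)\Big)
\ll1+\sum_\chi I(\chi)f(\chi)^{-1-\delta},
\]
which is finite by (\ref{jutila}). \qed

\smallskip
This proves Theorem \ref{sum}. If we take the list of positive candidates and the set
of all cores, then $M_\calC=M_n^+$. So part (4) of the Main Theorem holds. In the
rest of the paper we use the list $1,-1,2,-2,\ldots$, and the task is to discard the
isotropic forms.

\section{The spectrum, case $n=4$}

By the Hasse--Minkowski theorem, an indefinite form is anisotropic if and only if some
$F_p$ is anisotropic. For $n=4$, Proposition \ref{local}(3) shows that such a prime
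must be wild. Thus anisotropy depends only on the core. Let $\calC$ be the set of
cores of anisotropic forms. It is non-empty, since $x^2+y^2-3z^2-3w^2$ is anisotropic
at $3$. Then $M_4=M_\calC$, and Theorem \ref{sum} gives part (1) of the Main Theorem.

\smallskip
One may prefer to identify $F$ with $-F$. For $n=3$ this divides the count by exactly
$2$. For $n=4$ the resulting count is $\frac12\alpha_4X\log X+O(X)$. To see this,
suppose that $F$ is equivalent to $-F$. At a tame prime $p$ the reduction of $F$ has
rank $3$, and comparing discriminants shows that $p\equiv1\pmod4$. The sum of
$2^{\omega(b)}$ over the squarefree $b\leq Y$ composed of such primes is at most the
number of ideals of norm at most $Y$ in $\bbZ[i]$, which is $O(Y)$. So these forms
contribute $O(X\sum_cu_c|\calX|)=O(X)$ classes.

\section{The spectrum, case $n=3$}\label{ternary}

A ternary form can be anisotropic at a tame prime. Of the two tame classes with a
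given determinant, exactly one is isotropic, and the condition in Proposition
\ref{local}(4) says that the number of anisotropic places is even. Let $\calC_0$ be
the set of cores that are isotropic at all $p\mid2m$. If $c\notin\calC_0$, all forms
with core $c$ are anisotropic. If $c\in\calC_0$ and $b>1$ is admissible, then exactly
one of the $2^{\omega(b)-1}$ genera in Proposition \ref{genera} is isotropic.

Let $B_c(Y)$ be the number of isotropic classes with core $c$ and $1<b\leq Y$, and let
$\calC$ be the set of all cores. Put $\sigma=9/10$. Claims 1 and 2 give
\begin{equation}\label{difference}
M_3(X)=M_\calC(X)-\sum_{c\in\calC_0}B_c(u_cX)+O(X^\sigma).
\end{equation}
For $c\in\calC_0$, Proposition \ref{classnumber} shows that
$B_c=\sum_{\xi\in\Xi}B_{c,\xi}$, where
\[
B_{c,\xi}(Y)=\frac1{|\calX|}\sum_{\chi\in\calX}\chi(b_0)\sum_{1<b\leq Y}h_{\chi,\xi}(b).
\]
Here $h_{\chi,\xi}$ is the multiplicative function supported on the squarefree integers
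with no prime factor in $S$, and given by
$h_{\chi,\xi}(p)=\chi(p)(1+\xi(p))/2$ for $p\notin S$.

\begin{lemma}\label{trivialxi}
There is a constant $\beta'$ such that
$\sum_{c\in\calC_0}B_{c,1}(u_cX)=\beta'X+O(X^\sigma)$.
\end{lemma}
\begin{proof}
The Dirichlet series of $h_{\chi,1}$ is $L(w,\chi)\sum_dg(d)d^{-w}$, where
$\sum_d|g(d)|d^{-\sigma}\ll m^\eps$ by Lemma \ref{fewprimes}. The sum
$\sum_{k\leq y}\chi(k)$ equals $y$ if $\chi=1$, and $0$ otherwise, up to an error of at
most $\min(y,q)\leq y^\sigma q^{1-\sigma}$. As in Proposition \ref{onecore}, it follows
that
\[
B_{c,1}(Y)=\beta'_cY+O(Y^\sigma q^{1-\sigma}m^\eps),\qquad\beta'_c\ll m^\eps .
\]
Now sum over $c$ using Proposition \ref{converge}(1).
\end{proof}

For $\xi\neq1$ we use the following uniform version of the Landau--Selberg--Delange
theorem \cite[Theorem 13.2]{Ko}. Let $h$ be multiplicative with $|h|\leq1$, let
$0\leq z\leq1$, and let $Q\geq3$. Assume that, for every $A>0$,
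\begin{equation}\label{primes}
\sum_{p\leq x}h(p)\log p=zx+O_A\big(x(\log x)^{-A}\big)\qquad\text{ for }x\geq Q .
\end{equation}
Then, for $\log Y\geq(\log Q)^2$,
\begin{equation}\label{lsd}
\sum_{b\leq Y}h(b)=\frac{C(h)}{\Gamma(z)}Y(\log Y)^{z-1}
+O\big((\log Q)^{O(1)}Y(\log Y)^{z-2}\big),
\end{equation}
where $C(h)=\prod_p(1-1/p)^z\sum_{k\geq0}h(p^k)p^{-k}$. The main term vanishes for
$z=0$. The implied constant depends only on those in (\ref{primes}).

\begin{lemma}\label{otherxi}
There are numbers $\gamma_c\geq0$ such that $\gamma=\sum_{c\in\calC_0}\gamma_cu_c$ is
finite and
\[
\sum_{c\in\calC_0}\ \sum_{\xi\neq1}B_{c,\xi}(u_cX)
=\frac{\gamma X}{\sqrt{\log X}}+O\Big(\frac X{(\log X)^{3/2}}\Big).
\]
Moreover $\gamma_c>0$ if $\Xi$ contains a character $\xi\neq1$ with $\xi(b_0)=1$.
\end{lemma}
\begin{proof}
Let $\xi\neq1$. The set $S$ consists of $O((\log 2m)^2)$ primes of size $O(m)$, and
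$q\leq8m$. By the Siegel--Walfisz theorem, $h_{\chi,\xi}$ satisfies (\ref{primes}) with
$Q=3\exp(m^\eps)$, uniformly in $c$, $\chi$ and $\xi$. Here $z=1/2$ if $\chi=1$ or
$\chi=\xi$, and $z=0$ otherwise. Also $h_{\xi,\xi}=h_{1,\xi}$, and a comparison of Euler
factors gives $0<C(h_{1,\xi})^2\ll L(1,\xi)\ll\log q$. Put
\[
\gamma_c=\frac1{\sqrt\pi\,|\calX|}\sum_{\xi\in\Xi,\ \xi\neq1}(1+\xi(b_0))\,C(h_{1,\xi})
\ll m^\eps .
\]
Then (\ref{lsd}) gives
\[
\sum_{\xi\neq1}B_{c,\xi}(Y)=\frac{\gamma_cY}{\sqrt{\log Y}}
+O\Big(\frac{m^\eps Y}{(\log Y)^{3/2}}\Big).
\]
This holds for all $Y\geq2$, because it is trivial when $\log Y\leq(\log Q)^2$.

Take $Y=u_cX$ with $X\geq4$. If $u_c\geq X^{-1/2}$, then $\log Y\geq\frac12\log X$, and
by (\ref{tbound})
\[
(\log Y)^{-1/2}=(\log X)^{-1/2}+O\big(m^\eps(\log X)^{-3/2}\big).
\]
By (\ref{summable}), the errors from these cores add up to $O(X(\log X)^{-3/2})$. For a
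core with $u_c<X^{-1/2}$, both $\sum_{\xi\neq1}B_{c,\xi}(u_cX)$ and $\gamma_cu_cX$ are
\[
\ll m^\eps u_cX\leq m^\eps u_c^{9/10}X^{19/20}.
\]
By (\ref{summable}) again, these terms add up to $O(X^{19/20})$.
\end{proof}

Equation (\ref{difference}), Theorem \ref{sum} and the two lemmas give part (2) of the
Main Theorem, with $\alpha_3=\alpha_\calC$ and $\beta_3=\beta_\calC-\beta'$, provided that
$\gamma\neq0$. This is shown by the next example.

\subsection{Example: $\gamma>0$}
Consider the isotropic form
\[
F=x^2+17^2y^2-17^4z^2 .
\]
It represents $1$, so $S=\{2,17\}$ and we can take $b_0=1$. We claim that the character
$\xi$ of the real field $\bbQ(\sqrt{17})$ lies in $\Xi$. In the proof of Proposition
\ref{classnumber} we can take all $j_p=1$. The character $\xi_2$ is trivial, since
$17\equiv1\pmod8$. It remains to show that $\theta_{17}$ consists of squares.

The orthogonal group of $L_{17}$ is generated by reflections \cite[92:4]{OM}. Write $v$
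for the $17$-adic valuation. If the reflection in a primitive vector $(x,y,z)$ preserves
$L_{17}$, then
\[
v(F(x,y,z))\leq k=\min\big(v(x),\,2+v(y),\,4+v(z)\big).
\]
Each of the three terms of $F$ has valuation at least $k$. A term can have valuation
exactly $k$ only if its variable is a unit, and then $k$ is $0$, $2$ or $4$,
respectively. So exactly one term has valuation $k$. Since $-1$ is a square modulo $17$,
it follows that $F(x,y,z)$ is a square in $\bbQ_{17}$. This proves the claim, and
$\gamma>0$ by Lemma \ref{otherxi}.

\section{Distinct points}

Finally we prove part (3) of the Main Theorem. Let $\Sigma$ be the set of the numbers
$1/\mu(F)$ with $F$ anisotropic, so that $N_n(X)$ counts the elements of $\Sigma$ up to
$X$. Let $\calC$ be the set of all cores if $n=3$, and the set of cores of anisotropic
forms if $n=4$. For $c\in\calC$ put
\[
\Sigma_c=\{b/u_c~|~b\text{ is admissible for }c\}.
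\]
This set has at most $u_cX$ elements up to $X$. By Claims 1 and 2 of Section
\ref{s:main}, all but $o(X)$ of the elements of $\Sigma$ up to $X$ lie in some
$\Sigma_c$. Conversely, if $b$ is admissible and $\omega(b)\geq2$, then $b/u_c\in\Sigma$.
For $n=3$ this is because at most one of the $2^{\omega(b)-1}$ genera is isotropic. So,
for each fixed $c$, all but $o(X)$ of the elements of $\Sigma_c$ up to $X$ lie in
$\Sigma$.

\begin{lemma}
Let $\calC'\subseteq\calC$ be finite and non-empty. There is $\delta(\calC')>0$ such that
$\bigcup_{c\in\calC'}\Sigma_c$ has $\delta(\calC')X+o(X)$ elements up to $X$.
\end{lemma}
\begin{proof}
Let $N$ be a positive integer divisible by $|t|^n$ and by all primes in $S$, for every
core in $\calC'$. Then $N/u_c$ is an integer composed of primes dividing $N$. Hence
$N\Sigma_c$ consists of the positive integers that lie in certain residue classes modulo a
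fixed power of $N$, and are not divisible by $p^2$ for any prime $p\nmid N$. A finite union
of such sets has the same description. By the sieve for squarefree numbers, a non-empty set
of this kind has a positive density.
\end{proof}

It follows that, for every such $\calC'$,
\[
\delta(\calC')\leq\liminf_{X\to\infty}\frac{N_n(X)}X
\leq\limsup_{X\to\infty}\frac{N_n(X)}X
\leq\delta(\calC')+\sum_{c\in\calC\setminus\calC'}u_c .
\]
By (\ref{summable}), the last sum tends to $0$ as $\calC'$ exhausts $\calC$. Thus
$N_n(X)/X$ has a finite positive limit $\delta_n$, and the proof of the Main Theorem is
complete.

\begin{cor}
For $n=3$ and $n=4$, the average multiplicity of the points $\mu\geq1/X$ of the Markoff
spectrum is asymptotic to $(\alpha_n/\delta_n)\log X$.
\end{cor}

\end{document}
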